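\documentclass[11pt,reqno]{amsart}

\usepackage{amsfonts}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\theoremstyle{plain}
 \newtheorem{theorem}{\bf Theorem}[section]
 \newtheorem{lemma}[theorem]{Lemma}
 \newtheorem{corollary}[theorem]{Corollary}
 \newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
 \newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}

\renewcommand{\a}{\alpha}
\renewcommand{\b}{\beta}
\newcommand{\g}{\gamma}
\renewcommand{\d}{\delta}
\newcommand{\e}{\varepsilon}
\renewcommand{\k}{\kappa}
\renewcommand{\o}{\omega}
\newcommand{\Ga}{\Gamma}
\newcommand{\De}{\Delta}

\newcommand{\ps}{\emptyset}
\newcommand{\sse}{\subseteq}
\newcommand{\f}{\Vdash}
\newcommand{\rest}{\upharpoonright}

\newcommand{\cp}{\mathcal P}
\newcommand{\cq}{\mathcal Q}
\newcommand{\crr}{\mathcal R}
\newcommand{\cg}{\mathcal G}
\newcommand{\ch}{\mathcal H}
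\newcommand{\cn}{\mathcal N}
\newcommand{\ce}{\mathcal E}

\newcommand{\seq}[1]{\left<#1\right>}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\cov}{\operatorname{cov}}

\title[The open coloring axiom with a large continuum]{Matrices of elementary submodels and the open coloring axiom with a large continuum}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Todorcevic's Open Coloring Axiom puts no upper bound on the continuum. If CH holds and $\kappa$ is an infinite cardinal with $\kappa^{\aleph_1}=\kappa$, then some cardinal preserving extension satisfies OCA and $2^{\aleph_0}=\kappa$. The extension is obtained by adding a generic matrix of countable elementary submodels and using it to guide a c.c.c. iteration with partial memory.
\end{abstract}

\maketitle

\section{Introduction}

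In this paper we settle the question of whether the Open Coloring Axiom decides the size of the continuum. This axiom, OCA, was formulated by Todorcevic \cite[Section 8]{partition}. It says that every open graph on a separable metrizable space either has an uncountable complete subgraph or is countably chromatic. Todorcevic showed that OCA is consistent with $2^{\aleph_0}=\aleph_2$ and that it implies $\mathfrak b=\aleph_2$. Whether it implies $2^{\aleph_0}=\aleph_2$ has, to the best of our knowledge, been open since then (see \cite{icm,remarks}). The closest results involve the earlier coloring axiom $\mathrm{OCA}_{\mathrm{ARS}}$ of Abraham, Rubin and Shelah \cite{ars}. Moore \cite{moore} proved that the two axioms together imply $2^{\aleph_0}=\aleph_2$, while Gilton and Neeman \cite{gilton} proved that $\mathrm{OCA}_{\mathrm{ARS}}$ alone is consistent with $2^{\aleph_0}=\aleph_3$. Farah, in unpublished work, obtained a large continuum together with the restriction of OCA to spaces of size $\aleph_1$. We show that the full axiom is consistent with an arbitrarily large continuum (Theorem \ref{main}). No large cardinals are used.

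The usual c.c.c. poset for an instance of OCA is built under CH, from an $\o_1$-sequence of vertices separated by a chain of countable elementary submodels. This goes back to the club method of \cite{ars}, and the use of CH is what limits the iteration to length $\o_2$. To get past $\o_2$ we replace chains by matrices. Matrices of models come from \cite{pfa} and were developed by Kuzeljevic and Todorcevic \cite{kt}. Asper\'o and Mota \cite{aspero} used them to combine other consequences of PFA with a large continuum. Our matrices share two features with those of \cite{kt}. First, since a row of a matrix may hold many models, two conditions of the same type can be joined row by row. This gives the $\o_2$-chain condition and, as with the branches of the Kurepa tree of \cite{kt}, a large family of objects of length $\o_1$. Second, models of the same row agree on any set of size $\aleph_1$ that they share. Unlike those of \cite{kt}, our matrices are countable, and of the isomorphism between the models of a row we keep only this agreement.

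The generic matrix selects the vertices used at each coordinate of a long finite support iteration. Each coordinate remembers only $\aleph_1$ earlier ones, so CH holds in the model it sees. Iterations with partial memory were used by Shelah \cite{shelah} and in \cite{gilton}, and a $\sigma$-closed preparation followed by a c.c.c. thinning is the pattern of Baumgartner's construction of almost disjoint families \cite{baumgartner}. The new difficulty is that coordinates which do not remember each other must not destroy each other's chain condition. One cannot separate all their vertices by models which know the whole iteration, because the height of such a model is a limit of the positions of the vertices. We ask for less. Each finite set $\Ga$ of mutually unrelated coordinates gets its own column of models, which know the vertices chosen in the memory of $\Ga$, and between two consecutive models of this column at least one coordinate of $\Ga$ stays idle. Section \ref{generic} shows that this can be arranged and Section \ref{ccc} that it suffices.

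\section{Preliminaries}\label{prelim}

Throughout the paper the ground model $V$ satisfies CH, $\k$ is an infinite cardinal with $\k^{\aleph_1}=\k$, and $\theta=(2^{\k})^+$. In particular, subsets of $\k$ of size $\aleph_1$ are bounded. For $A\sse\k$ let $o(A)$ be the least ordinal which includes $A$. The height of a countable elementary submodel $M$ is $\d_M=M\cap\o_1$.

A graph is a symmetric irreflexive relation. A set of vertices is complete if any two of its distinct elements are adjacent, and independent if no two are. Reals are elements of $2^\o$, identified with subsets of $\o$. Through fixed recursive bijections every real codes a closed subset of $(2^\o)^n$, for each $n$. Every real also codes a set of pairs $\set{s,t}$ of incomparable binary strings, and hence the open graph on $2^\o$ which is the union of the corresponding sets $([s]\times[t])\cup([t]\times[s])$.

It is enough to prove OCA for restrictions of these graphs to subsets of $2^\o$. Indeed, if $\set{U_n:n<\o}$ is a base of a metrizable space, then $x\mapsto\set{n:x\in U_n}$ is an injection with a continuous inverse. Note also that in an open graph the closure of an independent set is independent.

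\begin{definition}\label{dgen}
Let $K_1,\dots,K_n$ be open graphs on $2^\o$. Their product is the open graph on $(2^\o)^n$ in which $\bar u$ and $\bar v$ are adjacent if $(u_i,v_i)\in K_i$ for all $i$. A tuple $\bar x\in(2^\o)^n$ is \emph{generic over} a set $S$, for these graphs, if it belongs to no closed independent set of the product which is coded by a real in $S$.
\end{definition}

The first of the following two lemmas is a version of the argument by which the chain condition is usually proved for OCA (cf. \cite{partition}). The second one is the agreement between models of the same height (cf. \cite[Section 2]{kt}), and it is immediate from elementarity.

\begin{lemma}\label{concat}
Let $S_0\sse S_1$ be sets of reals closed under arithmetical definitions. Suppose that $\bar x$ is generic over $S_0$, that its entries are in $S_1$, and that $\bar z$ is generic over $S_1$. Then $\bar x^\frown\bar z$ is generic over $S_0$.
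\end{lemma}

\begin{proof}
Let $F$ be a closed set which is coded in $S_0$ and contains $\bar x^\frown\bar z$. The section $F_{\bar x}$ is coded in $S_1$ and contains $\bar z$, so it is not independent. Hence it meets two clopen sets $U,U'$ such that every element of $U$ is adjacent to every element of $U'$. By compactness, the set of all $\bar u$ such that $F_{\bar u}$ meets both $U$ and $U'$ is closed and has a code in $S_0$. It contains $\bar x$, so it has two adjacent elements $\bar u,\bar u'$. Pick $\bar v\in F_{\bar u}\cap U$ and $\bar v'\in F_{\bar u'}\cap U'$. Then $(\bar u,\bar v)$ and $(\bar u',\bar v')$ are adjacent elements of $F$.
\end{proof}

\begin{lemma}\label{agree}
If a countable $M\prec H_\theta$ contains a surjection $e:\o_1\to Y$, then $M\cap Y=e[\d_M]$.
\end{lemma}

Conditions of our c.c.c. iteration will be finite subsets of $\k\times\o_1$, so its names for reals can be listed in advance. For $A\sse\k$ let $\cn_A$ be the set of all countable subsets of $\o\times[A\times\o_1]^{<\o}$. The value of $\tau\in\cn_A$ under a filter $\cg$ is $\tau^{\cg}=\set{n:\exists r\in\cg\ (n,r)\in\tau}$. For each $A$ of size at most $\aleph_1$ use CH to fix an enumeration $\seq{\tau^A_\xi:\xi<\o_1}$ of $\cn_A$, and put
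\[
\cn_A(\d)=\set{\tau^A_\xi:\xi<\d}.
\]
If such an $A$ is nonempty, fix also a surjection $e_A:\o_1\to A$. Let $\ce\in V$ be the function which records these choices.

A \emph{matrix} $p$ consists of a countable ordinal $\d_p$, a sequence of rows $\seq{p(\d):\d\le\d_p}$, and a countable set $t_p\sse\k\times\d_p$. Each row is a countable family of finite nonempty subsets of $\k$, and $p(\d_p)$ is the top row. We write
\[
C^p_\Ga=\set{\d\le\d_p:\Ga\in p(\d)},\qquad T^p_\g=\set{\d:(\g,\d)\in t_p}.
\]
An entry $\Ga$ of the row $p(\d)$ will stand for a model of height $\d$, and $T^p_\g$ will be the set of positions of the vertices selected for the coordinate $\g$. For matrices $p,q$ let $q\le p$ mean that $\d_q\ge\d_p$ and that
\[
C^q_\Ga\cap(\d_p+1)=C^p_\Ga\ \text{ for }\Ga\in p(\d_p),\qquad
T^q_\g\cap\d_p=T^p_\g\ \text{ for }\set{\g}\in p(\d_p).
\]
For $A\sse\k$ the restriction $p\rest A$ has the same height $\d_p$. It is obtained by keeping only the entries $\Ga\sse A$ and replacing $t_p$ by $t_p\cap(A\times\o_1)$.

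A \emph{task} is a pair $(A,d)$, where $A\in[\k]^{\le\aleph_1}$ and $d$ is a set of at most $\aleph_1$ triples $(p,\xi,\tau)$ such that $p$ is a matrix, $\xi<\o_1$ and $\tau\in\cn_A$. Fix a list of length $\k$ in which every task occurs $\k$ times. We shall choose tasks $(A_\g,d_\g)$, $\g<\k$, with $A_\g\sse\g$. The set $A_\g$ is the memory of $\g$.

A set $B\sse\k$ is \emph{saturated} if $A_\g\sse B$ for all $\g\in B$. Ordinals are saturated, and each $A_\g$ will be saturated. For a finite nonempty $\Ga\sse\k$ let $A_\Ga=\bigcup_{\g\in\Ga}A_\g$ and $\Ga^*=\Ga\cup A_\Ga$. We say that $\Ga$ is a \emph{label} if $\Ga\cap A_\Ga=\ps$. Together with the tasks we shall choose, for each label $\Ga$, a name $\dot D_\Ga$ for a club in $\o_1$.

\begin{definition}\label{dP}
For a saturated set $B$, the poset $\cp_B$ consists of all matrices $p$ whose entries are labels included in $B$ and which satisfy:
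\begin{enumerate}
\item every row is a subset of the top row, every $C^p_\Ga$ is closed, and $T^p_\g\sse C^p_{\set{\g}}$ for every $\g$;
\item if $\Ga\in p(\d)$, then every label $\De\sse\Ga\cup e_{\Ga^*}[\d]$ is in $p(\d)$;
\item if $\abs{\Ga}\ge2$ and $\d<\d'$ are consecutive elements of $C^p_\Ga$, then there is $\g\in\Ga$ with $T^p_\g\cap[\d,\d')=\ps$;
\item if $\Ga\in p(\d)$, then $p\rest A_\Ga$ belongs to $\cp_{A_\Ga}$ and forces in this poset that $\d\in\dot D_\Ga$.
\end{enumerate}
We write $\cp$ for $\cp_\k$.
\end{definition}

If $A$ is saturated, then $p\mapsto p\rest A$ is an order preserving map of $\cp$ into $\cp_A$, and $p\le p\rest A$. Given a filter $\ch$ of conditions, put
\[\textstyle
C_\Ga=\bigcup_{p\in\ch}C^p_\Ga,\qquad T_\g=\bigcup_{p\in\ch}T^p_\g,\qquad \ch_B=\ch\cap\cp_B.
\]
Let $\dot x_{\g,\xi}\in\cn_{A_\g}$ be the unique $\tau$ such that $(p,\xi,\tau)\in d_\g$ for some $p\in\ch$. If there is no such $\tau$, or more than one, let $\dot x_{\g,\xi}=\ps$.

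\begin{definition}\label{dmodel}
Let $B\in V$ be saturated and let $\Ga$ be a label with $A_\Ga\sse B$ and $\Ga\cap B=\ps$. A \emph{$(\Ga,B)$-model} is a countable elementary submodel of the $H_\theta$ of $V[\ch_B]$, or of $V[\ch]$, which contains $\ce$, $\Ga$, $B$ and the sequences
\[
\seq{A_\a:\a\in B\cup\Ga},\quad
\seq{\dot x_{\a,\xi}:\a\in B\cup\Ga,\ \xi<\o_1},\quad
\seq{T_\a:\a\in B}.
\]
\end{definition}

It is essential that such a model need not contain $T_\g$ for $\g\in\Ga$.

We can now describe the recursion. At stage $\g$ we know the tasks of all $\b<\g$ and the names $\dot D_\Ga$ of all labels $\Ga\sse\g$. So we know $\cp_B$ for all saturated $B\sse\g$. Let $(A,d)$ be the $\g$-th task of the list. If $A$ is a saturated subset of $\g$ and all matrices occurring in $d$ are in $\cp_A$, put $(A_\g,d_\g)=(A,d)$. Otherwise put $A_\g=d_\g=\ps$. If $\Ga$ is a label with maximum $\g$, then $A_\Ga\sse\g$, and for $B=A_\Ga$ the objects listed in Definition \ref{dmodel} are determined by $\ch_B$. Let $\dot D_\Ga$ be a nice $\cp_{A_\Ga}$-name for a club all of whose elements are heights of $(\Ga,A_\Ga)$-models of $V[\ch_{A_\Ga}]$. Here $\o_1$ is preserved by Lemma \ref{limit} below, whose proof for $\cp_{A_\Ga}$ uses only the earlier stages.

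\section{Preserving CH}

We first isolate the way in which clause (4) will be verified.

\begin{lemma}\label{helper}
Let $r$ be a matrix of labels satisfying (1)--(3). Suppose that whenever $\Ga\in r(\d)$, the ordinal $\d$ is in the closure of
\[
\set{\e<\o_1:\exists q\in\cp\ (r\le q\ \&\ q\rest A_\Ga\f\e\in\dot D_\Ga)}.
\]
Then $r\in\cp$.
\end{lemma}

\begin{proof}
Otherwise choose $\Ga$ for which (4) fails, with $\max\Ga$ as small as possible. Then $r\rest\max\Ga$ is a condition, hence so is $r\rest A_\Ga$. It extends $q\rest A_\Ga$ whenever $r\le q$. Since $\dot D_\Ga$ is forced to be closed, $r\rest A_\Ga$ forces $C^r_\Ga\sse\dot D_\Ga$, a contradiction.
\end{proof}

\begin{lemma}\label{limit}
$\cp_B$ is $\sigma$-closed for every saturated $B$.
\end{lemma}

\begin{proof}
Let $\seq{p_n:n<\o}$ be decreasing. Define its \emph{limit} $r$ by $\d_r=\sup_n\d_{p_n}$, $t_r=\bigcup_nt_{p_n}$ and
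\[\textstyle
r(\d)=\bigcup\set{p_n(\d):\d\le\d_{p_n}}\ \text{ for }\d<\d_r,\qquad r(\d_r)=\bigcup_np_n(\d_{p_n}).
\]
Then $r\le p_n$ for all $n$, and (1) holds. Let $\Ga\in r(\d_r)$. A finite subset of $\Ga\cup e_{\Ga^*}[\d_r]$ is included in $\Ga\cup e_{\Ga^*}[\d_{p_n}]$ for all large $n$, which gives (2). Any two consecutive elements of $C^r_\Ga$ lie in some $C^{p_n}_\Ga$. Moreover $T^r_\g\cap\d_{p_n}=T^{p_n}_\g$ for $\g\in\Ga$, because $\set{\g}$ is in the top row of $p_n$ by (2). This gives (3). Finally, $C^r_\Ga$ is the closure of $\bigcup_nC^{p_n}_\Ga$, so Lemma \ref{helper} applies.
\end{proof}

\begin{lemma}\label{chain}
$\cp$ satisfies the $\o_2$-c.c.
\end{lemma}

\begin{proof}
Suppose that $\aleph_2$ conditions are given. By CH we may assume that they have the same height and that their top rows form a $\Delta$-system. By CH again, there are two of them, $p$ and $q$, such that $C^p_\Ga=C^q_\Ga$ for all $\Ga$ in the root and $T^p_\g=T^q_\g$ for all $\set\g$ in the root. Join them row by row: put $r(\d)=p(\d)\cup q(\d)$ and $t_r=t_p\cup t_q$. If $\Ga$ is an entry of $p$, then $C^r_\Ga=C^p_\Ga$ and $T^r_\g=T^p_\g$ for $\g\in\Ga$. The same is true for $q$. So $r$ satisfies (1)--(3) and $r\le p,q$. By Lemma \ref{helper} it is a condition.
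\end{proof}

\begin{corollary}\label{preserve}
$\cp$ adds no countable sequences of elements of $V$, and it preserves CH and all cardinals.
\end{corollary}

\section{The generic matrix}\label{generic}

In this section we show that each $\cp_A$ is a complete suborder of $\cp$ and that the sets $C_\Ga$ and $T_\g$ are unbounded. Call a pair $(A,B)$ of saturated sets with $A\sse B$ \emph{good} if any $p\in\cp_B$ and $q\in\cp_A$ such that $q\le p\rest A$ have a common extension in $\cp_B$.

\begin{lemma}\label{step}
Let $\b\in B$ and suppose that $B$ and $B'=B\setminus\set\b$ are saturated. Assume that $(\ps,B')$ is good and that $(A_\Ga,B')$ is good for every label $\Ga\sse B$. Let $p\in\cp_B$ and $q\in\cp_{B'}$ satisfy $q\le p\rest B'$. Let $M\prec H_\theta$ be countable and contain $B,\b,p,q,\ce,\cp$ and the sequences of the chosen tasks and names. Then there is $r\le p,q$ in $\cp_B$ such that $\d_r=\d_M$ and the top row of $r$ is the set of all labels $\Ga\sse B$ which belong to $M$.
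\end{lemma}

\begin{proof}
Note that $A_\Ga\sse B'$ for every label $\Ga\sse B$. For such a label $\Ga\in M$ and $\e<\d_M$, consider the set of all $q'\in\cp_{B'}$ such that $\d_{q'}>\e$ and $q'\rest A_\Ga\f\e'\in\dot D_\Ga$ for some ordinal $\e'>\e$. This set is in $M$, and it is dense in $\cp_{B'}$ because $(\ps,B')$ and $(A_\Ga,B')$ are good. If $q'$ is in $M$, then $\e'$ can be found in $M$. Choose a decreasing $\o$-sequence in $\cp_{B'}\cap M$ which starts with $q$ and meets all these sets, and let $s$ be its limit. Then $\d_s=\d_M$, all entries of $s$ are in $M$, and
\begin{equation}\label{eq1}
s\rest A_\Ga\f\d_M\in\dot D_\Ga\quad\text{for every label }\Ga\sse B\text{ in }M.
\end{equation}
Let $r$ have the required height and top row. Put $r(\d)=s(\d)\cup p(\d)$ for $\d\le\d_p$, put $r(\d)=s(\d)$ for $\d_p<\d<\d_M$, and put $t_r=t_s\cup t_p$.

Since $s\le p\rest B'$, we have $T^r_\g=T^s_\g$ for $\g\ne\b$ and $T^r_\b=T^p_\b$. There are three kinds of labels $\Ga$ in the top row of $r$. If $\Ga$ is an entry of $s$, then $C^r_\Ga=C^s_\Ga$. If $\Ga$ is an entry of $p$ containing $\b$, then $C^r_\Ga=C^p_\Ga\cup\set{\d_M}$. In the remaining case $C^r_\Ga=\set{\d_M}$. It follows that $r\le p,s$ and that (1) holds.

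Clause (2) holds for the top row by Lemma \ref{agree}, and for the other rows because it holds in $p$ and $s$. The only new instances of (3) concern the interval $[\d_p,\d_M)$ and labels containing $\b$, and this interval is disjoint from $T^r_\b$. Now Lemma \ref{helper} and (\ref{eq1}) show that $r$ is a condition.
\end{proof}

\begin{lemma}\label{good}
Every pair $(A,B)$ of saturated sets with $A\sse B$ is good.
\end{lemma}

\begin{proof}
We use induction on the triple $(o(B),o(A),o(B\setminus A))$, ordered lexicographically. Let $p\in\cp_B$ and $q\in\cp_A$ satisfy $q\le p\rest A$. If $A=B$, then $q$ is a common extension. Otherwise let $\nu=o(B\setminus A)>0$.

\vskip2mm
Case I, $\nu=\b+1$. All elements of $B$ above $\b$ are in $A$, so $B'=B\setminus\set\b$ is saturated. The pair $(A,B')$ precedes $(A,B)$. Hence $q$ and $p\rest B'$ have a common extension $q'\in\cp_{B'}$.

Let $A'$ be either $\ps$ or $A_\Ga$ for a label $\Ga\sse B$, and note that $o(A')<o(B)$. If $\b=\max B$, then $o(B')<o(B)$. If not, then $o(B')=o(B)=o(A)>o(A')$. In both cases $(A',B')$ precedes $(A,B)$, so it is good. Lemma \ref{step} now gives a common extension of $p$ and $q'$.

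\vskip2mm
Case II, $\nu$ is a limit ordinal. For $\xi<\nu$ the set $B_\xi=A\cup(B\cap\xi)$ is saturated. We check that $(B_\xi,B_\zeta)$ precedes $(A,B)$ whenever $\xi\le\zeta<\nu$. This is clear if $o(B_\zeta)<o(B)$. Otherwise $o(A)=o(B)$, since $\zeta<\nu\le o(B)$. Then the two triples agree in the first two places, and $o(B_\zeta\setminus B_\xi)\le\zeta<\nu$.

Choose $0=\xi_0\le\xi_1\le\dots$ below $\nu$ so that each entry of $p$ is included in some $B_{\xi_n}$. Let $q_0=q$, and let $q_{n+1}\in\cp_{B_{\xi_{n+1}}}$ be a common extension of $q_n$ and $p\rest B_{\xi_{n+1}}$. The limit of this sequence extends $q$ and every $p\rest B_{\xi_n}$, hence also $p$.
\end{proof}

If two conditions of $\cp_A$ have a common extension $r\in\cp$, then $r\rest A$ is a common extension in $\cp_A$. Together with Lemma \ref{good}, this shows that $\cp_A$ is a complete suborder of $\cp$. From now on $\ch$ is $\cp$-generic over $V$. Thus $\ch_A=\set{p\rest A:p\in\ch}$ is $\cp_A$-generic over $V$ for every saturated $A\in V$.

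\begin{theorem}\label{matrix}
In $V[\ch]$ the following hold for every $\g<\k$ and every label $\Ga$.
\begin{enumerate}
\item[(a)] $C_\Ga$ is a club in $\o_1$, and $T_\g$ is an uncountable subset of $C_{\set\g}$.
\item[(b)] Every $\d\in C_\Ga$ is the height of a $(\Ga,A_\Ga)$-model $M$ such that $\d\in C_\De$ for all labels $\De\sse\Ga^*$ which belong to $M$.
\item[(c)] If $\abs\Ga\ge2$ and $\d<\d'$ are consecutive elements of $C_\Ga$, then there is $\b\in\Ga$ with $T_\b\cap[\d,\d')=\ps$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $p\in\cp$. Apply Lemma \ref{step} with $B=\Ga^*$ and $\b=\max\Ga$ to the conditions $p\rest B$ and $p\rest B'$. We get $r\le p\rest B$ in $\cp_B$, of arbitrarily large height, with $\Ga$ in its top row. By Lemma \ref{good} it is compatible with $p$. So $\ch$ contains arbitrarily high conditions $q$ with $\Ga\in q(\d_q)$. For each of them $C_\Ga\cap(\d_q+1)=C^q_\Ga$, and $T_\b\cap\d_q=T^q_\b$ for all $\b\in\Ga$. Hence $C_\Ga$ is a club and (c) holds. Part (b) follows from clauses (4) and (2) and Lemma \ref{agree}.

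It remains to see that $T_\g$ is unbounded. Let $p$ have $\set\g$ in its top row and let $B=A_\g\cup\set\g$. As above, find $r\le p\rest B$ in $\cp_B$ with $\d_r>\d_p$, and let $r'$ be obtained by adding $(\g,\d_p)$ to $t_r$. The only label included in $B$ which contains $\g$ is $\set\g$, and $\g$ is not in the memory of any element of $B$. So clauses (3) and (4) are not affected, and $r'$ is a condition of $\cp_B$ below $p\rest B$. A common extension of $r'$ and $p$ forces $\d_p\in T_\g$. Since $p$ can first be extended to have an arbitrarily large height, we are done.
\end{proof}

\section{Countable chain condition}\label{ccc}

In this section we work in $V[\ch]$. We define a poset $\crr$ of finite subsets of $\k\times\o_1$, ordered by reverse inclusion. For such a set $r$ write $r(\g)=\set{\d:(\g,\d)\in r}$ and $r\rest B=r\cap(B\times\o_1)$. For saturated $B$ let $\crr_B=\set{r\in\crr:r=r\rest B}$, and for a filter $\cg$ let $\cg_B=\cg\cap\crr_B$. If $A\in V$ has size at most $\aleph_1$, put
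\[
S(A,\d)=\set{\tau^{\cg}:\tau\in\cn_A(\d)}.
\]

The definition is by recursion on $\g$. In the extension by $\crr_{A_\g}$, let $x_{\g,\xi}$ be the value of $\dot x_{\g,\xi}$, and let $K_\g$ be the open graph coded by $x_{\g,0}$. Call $(\g,\d)$ a \emph{point} if $\d\in T_\g$ and $x_{\g,\d}$ is generic over $S(A_\g,\d)$ for $K_\g$. Let $\cq_\g$ be the set of all finite $a\sse\o_1$ such that $(\g,\d)$ is a point for each $\d\in a$ and $(x_{\g,\d},x_{\g,\e})\in K_\g$ for all distinct $\d,\e\in a$. It is ordered by reverse inclusion.

\begin{definition}\label{dR}
A finite set $r\sse\k\times\o_1$ is in $\crr$ if, for every $\g$ with $r(\g)\ne\ps$, the set $r\rest A_\g$ belongs to $\crr_{A_\g}$ and forces in this poset that $r(\g)\in\dot\cq_\g$.
\end{definition}

\begin{lemma}\label{memory}
Let $B$ be saturated. If $r\in\crr$ and $s\in\crr_B$ extends $r\rest B$, then $r\cup s\in\crr$. Hence $\crr_B$ is a complete suborder of $\crr$. If $\b\notin B$ and $A_\b\sse B$, then $\crr_{B\cup\set\b}$ embeds densely into $\crr_B*\dot\cq_\b$.
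\end{lemma}

\begin{proof}
Restrictions of conditions to saturated sets are clearly conditions. Let $u=r\cup s$. We check the requirement of Definition \ref{dR} for $u$ by induction on $\g$. If $\g\in B$, then $u(\g)=s(\g)$ and $u\rest A_\g=s\rest A_\g$. If $\g\notin B$, then $u(\g)=r(\g)$, and by induction $u\rest A_\g$ is a condition extending $r\rest A_\g$. For the last statement, note that if $s\in\crr_B$ forces $a\in\dot\cq_\b$, then so does $s\rest A_\b$, by the first statement applied to $A_\b$.
\end{proof}

Thus $\seq{\crr_\g,\dot\cq_\g:\g<\k}$ is a finite support iteration with limit $\crr$. The statement $a\in\cq_\g$ is a Borel statement about the values of countably many names, so forcing it is absolute between transitive models which contain the parameters. In particular, every $(\Ga,B)$-model $M$ contains $\crr_B$. Suppose that $\crr_B$ is c.c.c., so that all reals of its extension have names in $\cn_B$. Then Lemma \ref{agree} gives
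\begin{equation}\label{eq2}
M[\cg_{A_\De}]\cap2^\o=S(A_\De,\d_M)\quad\text{for every label }\De\sse\Ga\cup B\text{ in }M.
\end{equation}
The right side does not depend on $M$ but only on its height. This lets us pass from one model to another within a row.

For the next two lemmas fix $\eta<\k$ such that $\crr_\eta$ is c.c.c., and a filter $\cg$ which is $\crr_\eta$-generic over $V[\ch]$. Let $\Ga\sse\eta+1$ be a label. A \emph{$\Ga$-tuple above $\d$} is a tuple $(x_{\g_1,\d_1},\dots,x_{\g_n,\d_n})$, where $n\ge1$ and the $(\g_i,\d_i)$ are distinct points with $\g_i\in\Ga$ and $\d_i\ge\d$. Its genericity always refers to the graphs $K_{\g_1},\dots,K_{\g_n}$.

\begin{lemma}\label{peel}
Let $M$ be a $(\Ga,B)$-model of height $\d$, where $B\sse\eta$ and $\Ga\sse\eta+1$. Suppose that for every label $\De\in M$ with $\Ga\sse\De\sse\Ga\cup B$, all $\De$-tuples above $\d$ are generic over $S(A_\De,\d)$. Then all $\Ga$-tuples above $\d$ are generic over $M[\cg_B]$.
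\end{lemma}

\begin{proof}
Let $W$ be the structure of Definition \ref{dmodel} with $M\prec W$. For $\De$ as in the statement, put $B(\De,\a)=A_\De\cup(B\cap\a)$. We prove the following by induction on the ordinals $\a\le o(B)$ which belong to $M$.
\begin{itemize}
\item[$(*)_\a$] If $\De$ is as in the statement and $\De\cap B\cap\a=\ps$, then every $\De$-tuple $\bar x$ above $\d$ is generic over $M[\cg_{B(\De,\a)}]$.
\end{itemize}
The case $\a=o(B)$ and $\De=\Ga$ is the lemma, and $(*)_0$ follows from the hypothesis and (\ref{eq2}). Note that $\bar x\in W[\cg_{A_\De}]$.

\vskip2mm
Case I, $\a=\b+1$. Let $B'=B(\De,\b)$. If $\b\notin B$ or $\b\in A_\De$, then $B(\De,\a)=B'$ and there is nothing to prove. Otherwise $\De'=\De\cup\set\b$ is a label, because $\b\notin A_\De$ and $A_\b\sse B\cap\b$ is disjoint from $\De$. Moreover $B(\De',\b)=B'$. So by $(*)_\b$ all $\De'$-tuples above $\d$ are generic over $N=M[\cg_{B'}]$.

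By Lemma \ref{memory}, $W[\cg_{B(\De,\a)}]$ is a $\cq_\b$-extension of $W[\cg_{B'}]$. Suppose that $(*)_\a$ fails for $\bar x$. Then there are a $\cq_\b$-name $\dot Z\in N$ for an independent set and $a\in\cq_\b$ such that $a\f\bar x\in\dot Z$. Let $a_0=a\cap\d$, let $\e_1<\dots<\e_k$ enumerate $a\setminus\d$, and let $z_i=x_{\b,\e_i}$. Here $k$ may be $0$. Choose clopen sets $U_i\ni z_i$ such that $U_i\times U_j\sse K_\b$ for $i\ne j$. In $W[\cg_{B'}]$ let $E$ be the set of all tuples $\bar u^\frown(x_{\b,\xi_1},\dots,x_{\b,\xi_k})$ such that $x_{\b,\xi_i}\in U_i$ for all $i$ and
\[
a_0\cup\set{\xi_1,\dots,\xi_k}\ \text{ is in }\cq_\b\text{ and forces }\bar u\in\dot Z.
\]
Then $E\in N$, and $E$ contains $\bar x^\frown\bar z$, which is a $\De'$-tuple above $\d$. So the closure of $E$ is not independent, and neither is $E$. Take two adjacent elements of $E$, given by $\bar u,\bar\xi$ and $\bar u',\bar\xi'$. The reals $x_{\b,\xi_i}$ and $x_{\b,\xi'_j}$ are adjacent in $K_\b$ for all $i,j$. For $i=j$ this is the definition of the product, and for $i\ne j$ it is the choice of the sets $U_i$. Therefore the union of the two conditions is in $\cq_\b$. It forces the adjacent tuples $\bar u$ and $\bar u'$ into $\dot Z$, a contradiction.

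\vskip2mm
Case II, $\a$ is a limit ordinal. Suppose that $\bar x$ belongs to a closed independent set coded by $\tau^\cg$, where $\tau\in M\cap\cn_{B(\De,\a)}$. If $\a$ has uncountable cofinality, then $\tau\in\cn_{B(\De,\b)}$ for some $\b\in M\cap\a$, contrary to $(*)_\b$.

Otherwise $M\cap\a$ is cofinal in $\a$. Pick $r\in\cg_{B(\De,\a)}$ which forces over $W$ that $\tau$ codes an independent set containing the tuple of names for $\bar x$. Pick $\b\in M\cap\a$ with $r\in\crr_{B(\De,\b)}$. In $W[\cg_{B(\De,\b)}]$ let $Z$ be the set of all $\bar u$ such that the quotient $\crr_{B(\De,\a)}/\cg_{B(\De,\b)}$ forces that $\tau$ codes an independent set containing $\bar u$. Then $Z$ is independent, contains $\bar x$, and belongs to $M[\cg_{B(\De,\b)}]$. Its closure contradicts $(*)_\b$.
\end{proof}

\begin{lemma}\label{base}
If $\Ga\sse\eta+1$ is a label and $\d\in C_\Ga$, then every $\Ga$-tuple above $\d$ is generic over $S(A_\Ga,\d)$.
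\end{lemma}

\begin{proof}
Finite sets of ordinals are well ordered by letting $\De$ precede $\Ga$ when the maximum of their symmetric difference is in $\Ga$. We use induction on this order.

\begin{claim}\label{lower}
Every label $\De\sse\Ga^*$ different from $\Ga$ precedes $\Ga$.
\end{claim}

\begin{proof}
Let $\a$ be the maximum of the symmetric difference. If $\a\notin\Ga$, then $\a\in\De\cap A_\g$ for some $\g\in\Ga$. As $\g>\a$, we have $\g\in\De$. This is impossible because $\De$ is a label.
\end{proof}

Let $\bar x$ be a $\Ga$-tuple above $\d$, given by the points $(\g_i,\d_i)$. By Theorem \ref{matrix}(b) and (\ref{eq2}), for each $\e\in C_\Ga$ the set $S(A_\Ga,\e)$ is closed under arithmetical definitions and contains $x_{\g,\xi}$ for all $\g\in\Ga$ and $\xi<\e$. These sets increase with $\e$. Permuting the entries, write $\bar x$ as a concatenation of blocks, in increasing order, where a block consists of all entries whose positions $\d_i$ lie in one interval $[\e,\e')$ between consecutive elements of $C_\Ga$. By repeated use of Lemma \ref{concat}, it suffices to show that each such block is generic over $S(A_\Ga,\e)$.

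If $\Ga=\set\g$, then $T_\g\sse C_\Ga$, so the block consists of the single real $x_{\g,\e}$. It is generic over $S(A_\g,\e)$ by the definition of a point.

If $\abs\Ga\ge2$, then by Theorem \ref{matrix}(c) the block is a $\Ga'$-tuple above $\e$ for some nonempty proper subset $\Ga'$ of $\Ga$. Let $M$ be the $(\Ga,A_\Ga)$-model of height $\e$ given by Theorem \ref{matrix}(b). It is also a $(\Ga',A_\Ga)$-model. If $\De\in M$ is a label with $\Ga'\sse\De\sse\Ga'\cup A_\Ga$, then $\e\in C_\De$, and $\De$ precedes $\Ga$ by Claim \ref{lower}. By induction all $\De$-tuples above $\e$ are generic over $S(A_\De,\e)$. So Lemma \ref{peel} shows that the block is generic over $M[\cg_{A_\Ga}]$, that is, over $S(A_\Ga,\e)$.
\end{proof}

\begin{theorem}\label{tccc}
$\crr$ satisfies the c.c.c. in $V[\ch]$.
\end{theorem}

\begin{proof}
Since the iteration has finite supports, it is enough to assume that $\crr_\eta$ is c.c.c. and to show that $\cq_\eta$ is c.c.c. in $V[\ch][\cg]$, where $\cg$ is $\crr_\eta$-generic. Let $I\sse\cq_\eta$ be an antichain. In $V[\ch]$ take a $(\set\eta,\eta)$-model $M\prec H_\theta$ which contains a name for $I$ and the function $\De\mapsto C_\De$. Its height $\d$ belongs to $C_\De$ for every label $\De\in M$. By Lemmas \ref{base} and \ref{peel}, all $\set\eta$-tuples above $\d$ are generic over $M[\cg]$.

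Suppose that some $a\in I$ is not included in $\d$. Let $a_0=a\cap\d$, let $\e_1<\dots<\e_k$ enumerate $a\setminus\d$, and choose clopen sets $U_i\ni x_{\eta,\e_i}$ with $U_i\times U_j\sse K_\eta$ for $i\ne j$. Let
\[
E=\set{(x_{\eta,\xi_1},\dots,x_{\eta,\xi_k})\in U_1\times\dots\times U_k:\ a_0\cup\set{\xi_1,\dots,\xi_k}\in I},
\]
where $\xi_1<\dots<\xi_k$ range over the ordinals above all elements of $a_0$. Two adjacent elements of $E$ would come from two distinct compatible elements of $I$. So $E$ is independent. But $E\in M[\cg]$, and $E$ contains the generic tuple $(x_{\eta,\e_1},\dots,x_{\eta,\e_k})$. This contradiction shows that $I\sse[\d]^{<\o}$, so $I$ is countable.
\end{proof}

\section{Open colorings}

Recall that $\cov(\mathcal M)$ is the least number of meager sets which cover $2^\o$.

\begin{theorem}[CH]\label{main}
Let $\k$ be an infinite cardinal with $\k^{\aleph_1}=\k$. Then $\cp*\dot\crr$ preserves all cardinals and forces OCA together with $2^{\aleph_0}=\cov(\mathcal M)=\k$.
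\end{theorem}

\begin{proof}
Cardinals are preserved by Corollary \ref{preserve} and Theorem \ref{tccc}. Every real of the extension is the value of a member of $\cn_\k$, so the continuum is at most $\k$.

\begin{claim}\label{coca}
In $V[\ch]$, the poset $\crr$ forces OCA.
\end{claim}

\begin{proof}
Let $\sigma\in\cn_\k$, let $\dot K$ be the name for the open graph coded by $\sigma$, and let $\dot X$ be a name for a subset of $2^\o$. Suppose that $r\in\crr$ forces that $\dot X$ is not covered by countably many $\dot K$-independent sets. We find an extension of $r$ which forces that $\dot X$ has an uncountable complete subset.

For every countable $s\sse\cn_\k$ choose $F(s)\in\cn_\k$ such that $r$ forces that the value of $F(s)$ is in $\dot X$ and is generic, for $\dot K$, over the set of values of the members of $s$. The domain of $F$ and all its values are in $V$. Go back to $V$ and fix a $\cp$-name $\dot F$ for $F$ which is forced to be a function from $[\cn_\k]^{\le\o}$ to $\cn_\k$. For each $s$ fix a maximal antichain $J_s\sse\cp$ of conditions deciding $\dot F(s)$. It has size at most $\aleph_1$ by Lemma \ref{chain}.

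By CH, if $\abs A\le\aleph_1$, then $\cn_A$ has only $\aleph_1$ countable subsets. So, closing off in $\o_1$ steps, we get a saturated set $A\in V$ of size at most $\aleph_1$ such that $\sigma\in\cn_A$ and, for every countable $s\sse\cn_A$, we have $J_s\sse\cp_A$ and all values of $\dot F(s)$ decided by members of $J_s$ are in $\cn_A$. Let $\mathbf 1$ be the empty matrix of height $0$ and put
\[
d=\set{(\mathbf 1,0,\sigma)}\cup\set{(p,\d,\tau):0<\d<\o_1,\ p\in J_{\cn_A(\d)},\ p\f\dot F(\cn_A(\d))=\tau}.
\]
The task $(A,d)$ occurs $\k$ times in our list. Hence $(A_\g,d_\g)=(A,d)$ for some $\g$ above $o(A)$ and above all coordinates of $r$.

In $V[\ch]$ we have $\dot x_{\g,0}=\sigma$ and $\dot x_{\g,\d}=F(\cn_A(\d))$ for $\d>0$. So for every $\d\in T_\g$ the condition $r$ forces that $(\g,\d)$ is a point and that $x_{\g,\d}\in\dot X$. By Lemma \ref{memory}, already $r\rest A$ forces $\set\d\in\dot\cq_\g$. Thus $r_\d=r\cup\set{(\g,\d)}$ is a condition. Since $T_\g$ is uncountable and $\crr$ is c.c.c., some extension of $r$ forces that uncountably many $r_\d$ are in the generic filter. The corresponding reals $x_{\g,\d}$ are pairwise adjacent, hence distinct. They form an uncountable complete subset of $\dot X$.
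\end{proof}

\begin{claim}\label{ccov}
In $V[\ch]$, the poset $\crr$ forces $\cov(\mathcal M)\ge\k$.
\end{claim}

\begin{proof}
Members of $\cn_\ps$ are just canonical names for the reals of $V$. Let two distinct reals be adjacent if their first difference is at an even place. The closure of a complete set of this graph is complete, and all complete sets and all independent sets are nowhere dense. In $V$ choose $y_\d$, for $0<\d<\o_1$, outside all closed nowhere dense sets coded by members of $\cn_\ps(\d)$. There is a task with empty memory which names this graph and these reals. It is used at a set $L$ of $\k$ coordinates.

Let $\g\in L$. Then $\cq_\g\in V[\ch]$, and $(\g,\d)$ is a point for every $\d\in T_\g$. The set $\set{y_\d:\d\in T_\g}$ is not complete, since otherwise its closure would be a nowhere dense set coded in $V$. So $\cq_\g$ has two incompatible conditions.

Let $\cg$ be $\crr$-generic. By the c.c.c., any family of fewer than $\k$ reals is included in $V[\ch][\cg_B]$ for some saturated $B\in V[\ch]$ of size less than $\k$. Choose a countably infinite $L'\sse L\setminus B$ in $V[\ch]$. Then $\crr_{B\cup L'}$ is the product of $\crr_B$ and the finite support product of the posets $\cq_\g$, $\g\in L'$. The latter adds a Cohen real over $V[\ch][\cg_B]$. So fewer than $\k$ meager sets do not cover $2^\o$.
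\end{proof}

Since $\cov(\mathcal M)\le2^{\aleph_0}$, the theorem follows from Claims \ref{coca} and \ref{ccov}.
\end{proof}

\section{Concluding remarks}

If the ground model satisfies GCH, then Theorem \ref{main} applies to every cardinal $\k$ of cofinality at least $\o_2$. For example, if ZFC is consistent, then so is OCA with $2^{\aleph_0}=\aleph_3$, and so is OCA with $2^{\aleph_0}=\aleph_{\o_2}$. Since $\cov(\mathcal M)\le\mathfrak d$, the axiom does not bound the dominating number either, although it decides $\mathfrak b$.

It follows that no consequence of OCA bounds the continuum. For instance, Farah \cite{farah} proved that OCA implies that all automorphisms of the Calkin algebra are inner, so this statement holds in all our models. On the other hand, when $\k>\aleph_2$, Moore's theorem \cite{moore} shows that $\mathrm{OCA}_{\mathrm{ARS}}$ fails in them, and Martin's Axiom fails because $\mathfrak b=\aleph_2$. We do not know whether the construction can be modified to give $\mathrm{MA}_{\aleph_1}$ as well.

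The proof of Lemma \ref{peel} depends on the fact that an independent set can be replaced by its closure, which is coded by a real. This is why the agreement (\ref{eq2}) between the models of a row is sufficient. Sets orthogonal to a P-ideal have no such codes, and our argument does not decide whether the P-ideal dichotomy is consistent with $2^{\aleph_0}>\aleph_2$.

\end{document}
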